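\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}

\def\Bo{{\mathfrak{B}}_o}
\def\E{\mathbb{E}}
\def\eps{\varepsilon}
\def\conn{\leftrightarrow}
\def\one{\mathbf{1}}

\title{Ferromagnetic Potts Model: The Computational Threshold\\ at Large Girth and Related Results}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Galanis, \v{S}tefankovi\v{c}, Vigoda and Yang proved that approximating the partition function of the ferromagnetic $q$-state Potts model on bipartite graphs of maximum degree $\Delta$ is \#BIS-hard when the edge activity $B$ exceeds the ordered/disordered point $\Bo$ of the $\Delta$-regular tree. It has been conjectured that $\Bo$ is the computational threshold. We prove this for graphs of large constant girth, for all $q\geq3$ and $\Delta\geq3$. For $B>\Bo$ the hardness persists under any constant lower bound on the girth. For $B<\Bo$ there is an FPTAS on all graphs whose girth is at least a constant depending on $q,\Delta,B$.

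We also obtain two results with no girth assumption. The first is an FPTAS up to $(1-O(q^{-1/\Delta}))\Bo$ for fixed $\Delta$, where earlier algorithms reached about $0.1\,\Bo$. The second is that, for all $q\geq 3$ and $B<\Bo$, no graph of maximum degree $\Delta$ has an ordered phase. Our algorithms use a linear program which needs only a tail bound on cluster sizes in the random-cluster model. The absence of order comes from a comparison with an integer-valued height function that becomes massless exactly at $\Bo$.
\end{abstract}

\section{Background}

\subsection{The Potts and Random-Cluster Models}

Fix integers $q,\Delta\geq3$ and an activity $B>1$. For a graph $H=(V,E)$, the ferromagnetic Potts model gives $\sigma:V\to[q]$ the weight $B^{j}$, where $j$ is the number of monochromatic edges. We write $Z(H)$ for the total weight and $\mu_H$ for the Gibbs distribution. In computational statements $B$ is rational.

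Set $w:=B-1$, and let $k(A)$ be the number of components of $(V,A)$. Then
\[
Z(H)=\sum_{A\subseteq E}q^{k(A)}w^{|A|}.
\]
The normalized terms of this sum form the \emph{random-cluster measure} $\phi_H$. Edges in $A$ are \emph{open}, and the components of $(V,A)$ are \emph{clusters}. We write $C_v$ for the vertex set of the cluster of $v$, and $u\conn v$ if $u\in C_v$. We use three standard facts \cite{Grimmett}.
\begin{itemize}
\item Giving the clusters independent uniform colors produces a sample of $\mu_H$.
\item Each edge is open with probability at least $w/(q+w)$.
\item Conditioned on the states of some edges, the probability that another edge is open is increasing in those states.
\end{itemize}

\subsection{Known Connections to Phase Transitions}

\#BIS is the problem of counting independent sets in bipartite graphs, which is conjectured to have no FPRAS \cite{DGGJ}. Goldberg and Jerrum \cite{GJ} showed that approximating $Z$ is \#BIS-hard for all $q\geq3$ and $B>1$. Galanis, \v{S}tefankovi\v{c}, Vigoda and Yang \cite[Theorem 2]{GSVY} obtained the same hardness on bipartite graphs of maximum degree $\Delta$ whenever $B$ is larger than
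\[
\Bo:=\frac{q-2}{(q-1)^{1-2/\Delta}-1}.
\]
At $\Bo$ the ordered phases overtake the disordered phase on a random $\Delta$-regular graph. This point lies strictly above the uniqueness threshold of the $\Delta$-regular tree. Coja-Oghlan et al.\ \cite{Meta} conjectured that the problem is tractable on all $\Delta$-regular graphs when $B<\Bo$, and they showed that metastability obstructs the usual Markov chains before that point.

The known worst-case algorithms stop well short of $\Bo$. Following \cite{BGP,BCHPT}, Carlson et al.\ \cite{CDFKPY} reached $\ln B\leq(1-\xi)\ln\Bo$ for $q$ and $\Delta$ large in terms of $\xi>0$. Recently Miao \cite{Miao} gave a near-linear time sampler for $B-1\leq0.1(\Bo-1)$ and all $q,\Delta\geq3$.

More is known for \emph{random} regular graphs. Helmuth, Jenssen and Perkins \cite{HJP} handled all temperatures when $q$ is large. Galanis, Goldberg and Smolarova \cite{GGS} used planting to sample for $B<\Bo$ and all $q,\Delta\geq3$. Blanca et al.\ \cite{BGPZ} proved rapid mixing of the Glauber dynamics throughout uniqueness. For arbitrary $\Delta$-regular graphs of girth $g$, Bencs, Borb\'enyi and Csikv\'ari \cite{BBC} determined $\frac1n\ln Z$ in the limit $g\to\infty$, and Narang \cite{Narang} gave algorithms with running time $\exp(O(ne^{-g}))\,\mathrm{poly}(n)$ at sufficiently low temperature.

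\subsection{Outline of Results}

We turn the hardness theorem of \cite{GSVY} into a sharp threshold on graphs of large girth (Section~\ref{sec:res-girth}). To our knowledge, this is the first worst-case class of graphs on which $\Bo$ is shown to separate tractability from hardness, for any $q\geq3$. We then drop the girth assumption. In Section~\ref{sec:res-all} we locate the computational threshold within a factor $1+o(1)$ as $q\to\infty$. In Section~\ref{sec:res-order} we show that $\Bo$ is exactly the threshold for the existence of an ordered graph of maximum degree $\Delta$.

\section{Results for the Potts Model}

\subsection{The Threshold at Large Girth}\label{sec:res-girth}

We consider the following problem.

\smallskip
\noindent{\bf Name.} \textsc{\#FerroPotts}$(q,B,\Delta,g)$.

\noindent{\bf Instance.} A graph $G$ of maximum degree at most $\Delta$ and girth at least $g$.

\noindent{\bf Output.} The partition function $Z(G)$.
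\smallskip

Its restriction to bipartite graphs is \textsc{\#BipFerroPotts}$(q,B,\Delta,g)$, and $\leq_{\mathrm{AP}}$ denotes approximation-preserving reducibility \cite{DGGJ}. An \emph{efficient sampler} outputs, in time polynomial in $n$ and $1/\eps$, a configuration whose law is within total variation distance $\eps$ of $\mu_G$.

\begin{theorem}\label{thm:main}
Let $q\geq3$, $\Delta\geq3$ and $B>1$.
\begin{enumerate}
\item If $B<\Bo$, then there is $g=g(q,\Delta,B)$ such that \textsc{\#FerroPotts}$(q,B,\Delta,g)$ has an FPTAS and an efficient sampler.
\item If $B>\Bo$, then $\textsc{\#BIS}\leq_{\mathrm{AP}}\textsc{\#BipFerroPotts}(q,B,\Delta,g)$ for every $g$.
\end{enumerate}
\end{theorem}

The main work is in Item 1. It assumes no regularity, expansion or randomness, and it covers the part of the non-uniqueness region below $\Bo$. Item 2 contains the theorem of \cite{GSVY} and is a short adaptation of their reduction.

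\subsection{Algorithms for All Graphs}\label{sec:res-all}

Define
\begin{equation}\label{eq:Lambda}
\gamma:=1+\frac wq,\qquad
\kappa:=\frac{1-B^{-1}}{1-(B\gamma)^{-1/2}},\qquad
\Lambda:=\frac{\kappa}{q}\Big(\frac B\gamma\Big)^{\Delta/2}.
\end{equation}

\begin{theorem}\label{thm:all}
Let $q,\Delta\geq3$. If $\Lambda<1$, then there are an FPTAS and an efficient sampler on all graphs of maximum degree at most $\Delta$.
\end{theorem}

For example, when $q=\Delta=3$ the theorem applies at $B=3$. Here $\Bo\approx3.85$, and the range in \cite{Miao} ends at about $1.28$. (The sampler of \cite{Miao} is much faster than ours.) For large $q$ the condition is asymptotically optimal, unless \#BIS has an FPRAS.

\begin{corollary}\label{cor:all}
The conclusion of Theorem~\ref{thm:all} holds if $\sqrt B\leq q^{1/\Delta}-1/\Delta$ or if $B\leq(q/2)^{2/\Delta}$. As $q\to\infty$, the first range extends to $B=(1-O(q^{-1/\Delta}))\Bo$ for fixed $\Delta$. The second extends to $\ln B=(1-O(1/\ln q))\ln\Bo$, uniformly in $\Delta$.
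\end{corollary}

\subsection{Absence of Order below $\Bo$}\label{sec:res-order}

The following parameters appear throughout the paper:
\begin{equation}\label{eq:lambda}
B_-:=1+\frac{w}{q-1},\qquad y:=\frac{B}{B_-},\qquad \lambda:=\frac{y^{\Delta/2}}{q-1}.
\end{equation}
The quantity $y=B(q-1)/(B+q-2)$ is larger than $1$, increases with $B$, and equals $(q-1)^{2/\Delta}$ at $\Bo$. Hence $\lambda<1$ if and only if $B<\Bo$.

\begin{theorem}\label{thm:order}
Let $q,\Delta\geq3$ and $1<B<\Bo$. For every graph $H$ of maximum degree at most $\Delta$ and every set $U$ of its vertices,
\[
\sum_{u,v\in U}\phi_H(u\conn v)\leq\frac{q\lambda}{(1-\lambda)^2}\,|U|.
\]
Consequently, under $\mu_H$, the number of vertices of $U$ with a given color has mean $|U|/q$ and variance at most $|U|/(1-\lambda)^2$.
\end{theorem}

For $B>\Bo$, the phase diagram in \cite{GSVY} makes this variance quadratic in the number of vertices on a random $\Delta$-regular graph, so the range of $B$ is sharp. The reduction of \cite{GSVY} encodes a spin by the color that is in excess on a large set of vertices. By Theorem~\ref{thm:order}, below $\Bo$ no graph of maximum degree $\Delta$ has a constant excess of this kind, whatever its cycle structure.

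\begin{remark}
We do not settle the conjecture of \cite{Meta} in full. For graphs with many short cycles, the activities between the range of Theorem~\ref{thm:all} and $\Bo$ remain open. Theorem~\ref{thm:order} bounds the cluster size on average over vertices, whereas our algorithm needs a tail bound at each vertex. We also make no claim at $B=\Bo$.
\end{remark}

\section{Cluster Sizes and Counting}\label{sec:clusters}

In this section we derive the algorithmic results from three lemmas. The first reduces counting to a tail bound, and is proved in Section~\ref{sec:LP}.

\begin{lemma}\label{lem:LP}
Fix $q,B,\Delta$ and $c>0$. Let $G$ have $n$ vertices and maximum degree at most $\Delta$. Suppose we are given $K$ such that
\begin{equation}\label{eq:tail}
\E_{\phi_H}\big[e^{c|C_v|}\big]\leq K
\end{equation}
for every subgraph $H$ of $G$ and every vertex $v$ of $H$. Then in time $(Kn/\eps)^{O(1)}$ one can deterministically approximate $Z(G)$ within a factor $1\pm\eps$, and one can sample $\mu_G$ within total variation distance $\eps$.
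\end{lemma}

The hypothesis involves only deletions, and never conditions on edges being open. This matters because, beyond the uniqueness threshold, such conditioning can force the ordered phase. The next two lemmas verify the hypothesis, and are proved in Sections~\ref{sec:girth} and~\ref{sec:general}.

\begin{lemma}\label{lem:girthtail}
If $B<\Bo$, there are $g,c,K>0$, depending only on $q,\Delta,B$, such that \eqref{eq:tail} holds for all graphs $H$ of maximum degree at most $\Delta$ and girth at least $g$.
\end{lemma}

\begin{lemma}\label{lem:alltail}
For every graph $H$ of maximum degree at most $\Delta$ and every vertex $v$, we have $\E_{\phi_H}[\Lambda^{-|C_v|}]\leq q/\kappa$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}, Item 1, and of Theorem~\ref{thm:all}]
Both classes of graphs are closed under taking subgraphs. Apply Lemma~\ref{lem:LP} with Lemma~\ref{lem:girthtail} in the first case, and with Lemma~\ref{lem:alltail} and $c=\ln(1/\Lambda)$ in the second.
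\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
Since $\gamma>1$, we have $\kappa\leq1+B^{-1/2}$, and therefore $q\Lambda\leq B^{\Delta/2}+B^{(\Delta-1)/2}$. This is less than both $(\sqrt B+1/\Delta)^{\Delta}$ and $2B^{\Delta/2}$, which gives the two conditions.

For the asymptotics, put $y_o=(q-1)^{2/\Delta}$ and $x=(y_o-1)/(q-2)$, so that $\Bo=y_o/(1-x)$. For fixed $\Delta\geq3$ we have $x=O(q^{2/\Delta-1})=O(q^{-1/\Delta})$. Uniformly in $\Delta$, the bound $y_o-1\leq y_o\min\{1,\ln y_o\}$ gives $x=O(q^{-1/3})\min\{1,\ln y_o\}$. Thus $\ln\Bo=(1+O(q^{-1/3}))\ln y_o$.
\end{proof}

Both tail bounds start from the same estimate. For $S\subseteq V$, let $E(S)$ be the set of edges inside $S$, let $e(S)=|E(S)|$, and let $m(S)$ be the number of edges with at least one endpoint in $S$. Put
\[
W(S):=\sum_{A\subseteq E(S):\ (S,A)\text{ connected}}w^{|A|}.
\]
Adding an isolated vertex multiplies $Z$ by $q$. Adding an edge $\{u,v\}$ multiplies it by $1+w\,\mu(\sigma_u=\sigma_v)\geq\gamma$. Hence
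\begin{equation}\label{eq:delete}
Z(H)\geq q^{|S|}\gamma^{m(S)}Z(H-S).
\end{equation}
This holds for every positive integer $q$. It follows that, for $S\ni v$,
\begin{equation}\label{eq:cluster}
\phi_H(C_v=S)=\frac{q\,W(S)\,Z(H-S)}{Z(H)}\leq q\,W(S)\,q^{-|S|}\gamma^{-m(S)}.
\end{equation}

\section{Cluster Sizes at Large Girth}\label{sec:girth}

In this section we prove Lemma~\ref{lem:girthtail}. We do not count the sets $S$ in \eqref{eq:cluster}. Instead we show that the right side of \eqref{eq:cluster} is exponentially smaller than the probability of the cluster $S$ in an auxiliary model, and we use that these probabilities sum to at most one.

The auxiliary model is the rank two approximation of Bencs, Borb\'enyi and Csikv\'ari \cite{BBC}. Its configurations are sets $U\subseteq V$, and its partition function is
\begin{equation}\label{eq:Y}
Y(H):=\sum_{U\subseteq V}B^{e(U)}(q-1)^{|V\setminus U|}B_-^{\,e(V\setminus U)}.
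\end{equation}
Expand $B^{e(U)}=\sum_{A\subseteq E(U)}w^{|A|}$, keep the terms with $v\in U$, and group them by the component $S$ of $v$ in $(U,A)$. Every edge leaving $S$ contributes the factor $1$, so
\begin{equation}\label{eq:kraft}
\sum_{S\ni v}W(S)\frac{Y(H-S)}{Y(H)}\leq1.
\end{equation}
The next lemma says that, at large girth, $Y$ nearly satisfies the reverse of \eqref{eq:delete}.

\begin{lemma}\label{lem:edge}
Let $B<\Bo$. Then $(\Delta-1)w<q+w$. Moreover, for every $\eps>0$ there is $g$ such that
\[
Y(H)\leq(1+\eps)\,\gamma\,Y(H-e)
\]
for all graphs $H$ of maximum degree at most $\Delta$ and girth at least $g$, and all edges $e$ of $H$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:girthtail}]
Fix $\widetilde B\in(B,\Bo)$, and mark with a tilde all quantities evaluated at $\widetilde B$. The logarithmic derivative of $t\mapsto t(1+t/q)^{-(\Delta-1)}$ is $1/t-(\Delta-1)/(q+t)$. It is positive on $[w,\widetilde w]$ by the first part of Lemma~\ref{lem:edge}. We can therefore choose $\eps>0$ so that
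\[
\zeta:=(1+\eps)\frac{\widetilde\gamma}{\gamma}>1\qquad\text{satisfies}\qquad e^{-c}:=\frac{w}{\widetilde w}\,\zeta^{\Delta-1}<1.
\]
Take $g$ from Lemma~\ref{lem:edge} for $\widetilde B$ and $\eps$. Delete the edges meeting $S$ one at a time, and then the vertices of $S$, each of which contributes a factor $q$ to \eqref{eq:Y}. This gives
\begin{equation}\label{eq:Ydelete}
\widetilde Y(H)\leq q^{|S|}(\zeta\gamma)^{m(S)}\,\widetilde Y(H-S).
\end{equation}
A connected graph on $S$ has at least $|S|-1$ edges. So, for connected $S$,
\[
W(S)\leq(w/\widetilde w)^{|S|-1}\,\widetilde W(S),\qquad m(S)\leq(\Delta-1)(|S|-1)+\Delta.
\]
Substituting these bounds and \eqref{eq:Ydelete} in \eqref{eq:cluster} yields
\[
\phi_H(C_v=S)\leq q\,\zeta^{\Delta}e^{-c(|S|-1)}\;\widetilde W(S)\frac{\widetilde Y(H-S)}{\widetilde Y(H)}.
\]
By \eqref{eq:kraft} at $\widetilde B$, the bound \eqref{eq:tail} holds with $K=q\zeta^\Delta e^c$.
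\end{proof}

It remains to prove Lemma~\ref{lem:edge}. We use the observation of \cite{BBC} that \eqref{eq:Y} is an Ising model with a field, and we compare with trees by Griffiths' inequality as in Dembo and Montanari \cite{DM}.

\begin{proof}[Proof of Lemma~\ref{lem:edge}]
Let $e=\{x_1,x_2\}$ and $H'=H-e$. With probabilities taken in the model \eqref{eq:Y} on $H'$,
\begin{equation}\label{eq:ratio}
\frac{Y(H)}{Y(H')}=1+w\Pr(x_1,x_2\in U)+\frac{w}{q-1}\Pr(x_1,x_2\notin U).
\end{equation}
If $x_1,x_2$ belonged to $U$ independently with probability $1/q$, the right side would equal $\gamma$. We show that their joint law tends to this product law as $g\to\infty$, uniformly in $H$ and $e$.

Let $B_1=\sqrt{BB_-}$. The difference $e(U)-e(V\setminus U)$ equals $\sum_{u\in U}\deg(u)$ up to a constant. So the weight of $U$ is proportional to
\[
B_1^{\,e(U)+e(V\setminus U)}\prod_{u\in U}\lambda_u,\qquad\lambda_u:=\frac{y^{\deg(u)/2}}{q-1}\leq\lambda<1.
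\]
Set $s_u=-1$ for $u\in U$ and $s_u=+1$ otherwise. Then $s$ is a ferromagnetic Ising model with nonnegative fields. By Griffiths' second inequality \cite{Ginibre}, each of $\E s_{x_1}$, $\E s_{x_2}$ and $\E s_{x_1}s_{x_2}$ is increasing in all couplings and fields.

Suppose $g\geq2\ell+3$ with $\ell\geq1$. The balls of radius $\ell$ around $x_1$ and $x_2$ in $H'$ are then disjoint induced trees with no edge between them. We bound the three expectations from below by removing all couplings outside these trees, while keeping the values $\lambda_u$. We bound them from above by fixing $s_u=+1$ at depth $\ell$. In both systems $s_{x_1}$ and $s_{x_2}$ are independent. It is therefore enough to show that $\Pr(x_i\in U)\to1/q$ in both.

On each tree, either system is the model \eqref{eq:Y} with an extra factor for each vertex $u\in U$ of depth $\ell$. This factor is $y^{(\deg(u)-1)/2}$ in the first system and $0$ in the second. Let $R_u$ be $q-1$ times the odds of $u\in U$ in the subtree rooted at $u$, and put $d=\Delta-1$. At depth $\ell$ we have $R_u\in[0,y^{d/2}]$. At smaller depths,
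\[
R_u=\prod_{u'\text{ child of }u}f(R_{u'}),\qquad f(R):=\frac{BR+q-1}{R+B+q-2}.
\]
Every vertex, including the root, has at most $d$ children. The function $f$ is increasing and $f(1)=1$. With $T(R):=f(R)^d$, induction on the depth gives
\[
T^{\circ\ell}(0)\leq R_{x_i}\leq T^{\circ\ell}(y^{d/2}).
\]

Substitute $R=(q-1)y^{-1/2}e^{-t}$. Then $f(R)=\sqrt y\,e^{-\psi(t)}$, and $T$ becomes the map
\[
t\mapsto\ln(1/\lambda)+d\,\psi(t),\qquad\text{where }\psi(t):=\ln\frac{B_1e^t+1}{B_1+e^t}.
\]
We have $\psi(0)=0$ and $\psi'(t)=(B_1^2-1)/(B_1^2+1+2B_1\cosh t)$. So $\psi$ is increasing, concave and bounded on $[0,\infty)$. Since $\ln(1/\lambda)>0$, the map has exactly one fixed point in $[0,\infty)$. Its slope there is less than $1$, and every orbit starting in $[0,\infty]$ converges to it.

The points $R=0$ and $R=y^{d/2}$ correspond to $t=\infty$ and $t=\ln(1/\lambda)$. The fixed point $R=1$ corresponds to $t=\ln((q-1)/\sqrt y)>0$. Hence both bounds on $R_{x_i}$ tend to $1$ as $\ell\to\infty$, and $\Pr(x_i\in U)=R_{x_i}/(R_{x_i}+q-1)\to1/q$. Finally, the slope at the fixed point is $T'(1)=dw/(q+w)$, which gives the first assertion.
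\end{proof}

\begin{remark}
Item 1 of Theorem~\ref{thm:main} extends to graphs that reach girth $g$ after the deletion of a set $F$ of $O(\log n)$ edges. Indeed, adding an edge multiplies $\widetilde Y$ by a factor in $[1,\widetilde B]$. So \eqref{eq:Ydelete} holds with an extra factor $\widetilde B^{|F|}$, and $K$ becomes polynomial in $n$. A random $\Delta$-regular graph has this property with probability $1-o(1)$, so it admits a deterministic approximation scheme for every $B<\Bo$.
\end{remark}

\section{Cluster Sizes on General Graphs}\label{sec:general}

Without large girth we take Bernoulli percolation as the auxiliary model, as in the classical bounds on the number of lattice animals.

\begin{proof}[Proof of Lemma~\ref{lem:alltail}]
Fix an order of the edges, and explore the cluster of $v$ as follows. Start from $\{v\}$. Repeatedly examine the first unexamined edge with exactly one endpoint in the current set, and add its other endpoint if the edge is open. Stop when no such edge remains.

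Call the resulting list of answers a \emph{record}. A record determines the final set $S$, the spanning tree $T$ of open examined edges, the set $X$ of closed examined edges, and $I:=E(S)\setminus(T\cup X)$. The connected spanning subgraphs of $S$ that produce a given record are exactly those with edge set $T\cup A'$, where $A'\subseteq I$. Thus $W(S)$ is the sum of $w^{|T|}B^{|I|}$ over the records with final set $S$. Also
\[
|T|=|S|-1,\qquad m(S)=|T|+|I|+|X|,\qquad 2|T|+2|I|+|X|\leq\Delta|S|.
\]
Put $b=(B\gamma)^{-1/2}$, so that $w/B=\kappa(1-b)$. Since $B/\gamma\geq1$,
\[
w^{|T|}B^{|I|}\gamma^{-m(S)}
=\Big(\frac wB\Big)^{|T|}\Big(\frac B\gamma\Big)^{|T|+|I|}\gamma^{-|X|}
\leq\kappa^{|S|-1}\Big(\frac B\gamma\Big)^{\Delta|S|/2}(1-b)^{|T|}b^{|X|}.
\]
By \eqref{eq:cluster},
\[
\E_{\phi_H}\big[\Lambda^{-|C_v|}\big]\leq\frac q\kappa\sum_{\text{records}}(1-b)^{|T|}b^{|X|}.
\]
Each summand is the probability of its record when edges are open independently with probability $1-b$. The sum is therefore $1$.
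\end{proof}

\section{\#BIS-hardness at Large Girth}\label{sec:hard}

We use the reduction of \cite[Section 9]{GSVY}, whose gadget is due to Sly \cite{Sly}. The gadget depends on a parameter $n$ and on an integer $m'=o(n^{1/4})$.

Let $G_0$ be the union of $\Delta$ independent random perfect matchings between two sets of size $n+m'$. Delete $m'$ random edges of one matching. Call the resulting graph $\overline G$, and let $L$ be the set of endpoints of the deleted edges. On each side, make the vertices of $L$ the leaves of disjoint complete $(\Delta-1)$-ary trees of depth $\Theta(\log n)$. This gives the gadget $G$, whose \emph{terminals} are the roots of the trees.

Given a graph $H$, the graph $H^G$ has one copy of $G$ for each vertex of $H$. For each edge of $H$, it has one edge joining terminals on opposite sides of the two corresponding copies. No terminal is used twice. Both $G$ and $H^G$ are bipartite and have maximum degree $\Delta$. We need only the following consequence of the analysis in \cite{GSVY}.

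\begin{lemma}[{\cite[Lemmas 20 and 21]{GSVY}}]\label{lem:GSVY}
Let $B>\Bo$. For a suitable number and depth of the trees, there are constants $\theta>0$, $B^*>1$ and $D>0$, depending only on $q,\Delta,B$, such that $G$ has the following property with probability $1-o(1)$. For every graph $H$ with $n'\leq n^{\theta/4}$ vertices, the Potts partition function of $H$ at activity $B^*$ equals
\[
\big(1\pm O(n^{-\theta})\big)\,\frac{q^{n'}Z(H^G)}{D^{|E(H)|}Z(G)^{n'}}.
\]
\end{lemma}

\begin{lemma}\label{lem:gadgetgirth}
For every $g\geq3$ there is $p>0$ such that, for all large $n$, the gadget $G$ has girth at least $g$ with probability at least $p$. For large $n$, if $G$ has girth at least $g$, then so does every $H^G$.
\end{lemma}

\begin{proof}
The numbers of cycles of lengths $2,4,\dots$ up to $g$ in $G_0$ converge jointly to independent Poisson variables \cite[Section 7]{MWW}. So $G_0$ has girth greater than $g$ with probability bounded away from zero. In that case the two endpoints of a deleted edge are at distance at least $g$ in $\overline G$. Given $G_0$, the probability that two different deleted edges are within distance $g$ is $O(m'^2/n)=o(1)$. Thus, with probability bounded away from zero, $\overline G$ has girth at least $g$ and the vertices of $L$ are at mutual distance at least $g$ in $\overline G$.

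The attached trees form a forest. So a cycle of $G$ either lies in $\overline G$ or contains a path of $\overline G$ between two distinct vertices of $L$. In both cases its length is at least $g$.

A cycle of $H^G$ that is not contained in one copy of $G$ crosses some copy between two distinct terminals. These are at distance $\Omega(\log n)$ in that copy, which exceeds $g$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, Item 2]
By \cite{GJ}, it suffices to approximate the partition function at $B^*$ of a given graph $H$, with $n'$ vertices, within a factor $1\pm\eps$. Choose $n$ polynomial in $n'/\eps$ and large enough that Lemma~\ref{lem:GSVY} applies with error at most $\eps/10$.

Draw $\lceil5/p\rceil$ independent gadgets and keep the first with girth at least $g$. One exists with probability at least $1-e^{-5}$. With probability $1-o(1)$, all the gadgets drawn have the property in Lemma~\ref{lem:GSVY}. By Lemma~\ref{lem:gadgetgirth}, $G$ and $H^G$ are instances of \textsc{\#BipFerroPotts}$(q,B,\Delta,g)$. Oracle calls for $Z(G)$ with accuracy $\eps/(10n')$ and for $Z(H^G)$ with accuracy $\eps/10$ now give the required estimate.
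\end{proof}

\section{Comparison with a Height Function}\label{sec:order}

In this section we prove Theorem~\ref{thm:order}. The idea is to single out two colors and to refine them into the positive and the negative integers. All other colors are merged into the height $0$. The weights are chosen so that the refinement changes nothing on trees and can only strengthen clusters that contain cycles. The refined model is then translation invariant, apart from a mass term that vanishes when $\lambda=1$.

Fix $H=(V,E)$, and let $r:=q-2\geq1$. For $i,j\in\mathbb Z$ define
\[
\pi(j):=r(r+1)^{-|j|},\qquad Q(i,j):=y^{(|i|+|j|-|i-j|)/2}\Big(1+\frac wr\,\one\{i=j\}\Big).
\]
Give $h\in\mathbb Z^V$ the weight $\prod_u\pi(h_u)\prod_{\{u,v\}\in E}Q(h_u,h_v)$. Collecting the powers of $y$ at each vertex shows that this weight is proportional to
\begin{equation}\label{eq:height}
\prod_{u\in V}\lambda_u^{|h_u|}\prod_{\{u,v\}\in E}P(h_u-h_v),\qquad P(j):=y^{-|j|/2}+\frac wr\,\one\{j=0\},
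\end{equation}
where again $\lambda_u=y^{\deg(u)/2}/(q-1)\leq\lambda<1$. So the weights define a probability distribution with finite moments. The theorem follows from two lemmas about it.

\begin{lemma}\label{lem:compare}
For all $u,v\in V$, we have $\phi_H(u\conn v)\leq\frac q2\,\E[h_uh_v]$.
\end{lemma}

\begin{lemma}\label{lem:gauss}
For all $a\in\mathbb R^V$, we have $\E\big[(\sum_ua_uh_u)^2\big]\leq\frac{2\lambda}{(1-\lambda)^2}\sum_ua_u^2$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Sum Lemma~\ref{lem:compare} over $u,v\in U$, and apply Lemma~\ref{lem:gauss} to the indicator vector of $U$. For the variance, note that $\one\{\sigma_u=i\}$ and $\one\{\sigma_v=i\}$ have covariance $\frac{q-1}{q^2}\phi_H(u\conn v)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:compare}}

The values $\pi(j)$ with $j\geq1$ sum to $1$. Let $(X_u)_{u\in V}$ be independent with this distribution, and for $A\subseteq E$ put
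\[
J(A):=\E\prod_{\{u,v\}\in A}\frac{Q(X_u,X_v)-1}{w}.
\]
We first show that $J$ is increasing, by a positivity argument in the style of Ginibre \cite{Ginibre}.

\begin{lemma}\label{lem:J}
The function $J$ is finite, and $J(A)\leq J(A')$ whenever $A\subseteq A'$.
\end{lemma}

\begin{proof}
For $l,j\geq1$, let $\xi_l(j)$ be $0$ if $j<l$, be $-1$ if $j=l$, and be $r$ if $j>l$. We claim that, for $i,j\geq1$,
\begin{equation}\label{eq:haar}
Q(i,j)-B=\frac{w}{r(r+1)}\sum_{l\geq1}y^l\,\xi_l(i)\,\xi_l(j).
\end{equation}
For $i<j$ the left side is $y^i-B$, and the right side is $\frac{w}{r+1}\big(r\sum_{l=1}^{i-1}y^l-y^i\big)$. These agree because $y(1+\frac w{r+1})=B$ and $B(1-y^{-1})=\frac{wr}{r+1}$. In the case $i=j$, both expressions increase by $y^iw/r$. This proves \eqref{eq:haar}.

Next, every finite product $\prod_l\xi_l(X_u)^{n_l}$ has nonnegative expectation. To see this, let $l$ be the largest index with $n_l>0$. Where $\xi_l\neq0$, all $\xi_{l'}$ with $l'<l$ equal $r$. Moreover,
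\[
\E\,\xi_l(X_u)^{n_l}=\Pr(X_u\geq l)\,\frac{r(-1)^{n_l}+r^{n_l}}{r+1}\geq0,
\]
since $r\geq1$.

Now write $(Q-1)/w=1+(Q-B)/w$ and expand:
\[
J(A)=\sum_{A''\subseteq A}\E\prod_{\{u,v\}\in A''}\frac{Q(X_u,X_v)-B}{w}.
\]
By \eqref{eq:haar} and independence, each summand is a sum of nonnegative terms, so $J$ is increasing. The expansions converge absolutely. Indeed, the absolute values of the terms in \eqref{eq:haar} sum to $O(y^{(i+j)/2})$, and $\E\,y^{\Delta X_u/2}=r\sum_{j\geq1}\lambda^j<\infty$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Consider the pairs $(N,A)$ with $N\subseteq V$ and $A\subseteq E(N)$. Ordered by inclusion, they form a distributive lattice. Let $k(N,A)$ be the number of components of the graph $(N,A)$, and define the probability measure
\[
\nu(N,A)\propto2^{k(N,A)}\,w^{|A|}\,r^{|V\setminus N|}\Big(1+\frac wr\Big)^{e(V\setminus N)}.
\]
This is a diluted random-cluster measure of the kind studied by Graham and Grimmett \cite{GG}. We have $k(N,A)=k(A)-|V\setminus N|$, and both $k(A)$ and $e(V\setminus N)$ are supermodular. So $\nu$ satisfies the lattice condition, and the FKG inequality \cite{FKG} applies to it. Let $\mathcal E$ be the increasing event that $u,v$ lie in $N$ and in the same component of $(N,A)$.

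First, sample $\phi_H$ and color its clusters. Let $N$ be the set of vertices with color $1$ or $2$, and let $A$ be the set of open edges inside $N$. The weight of $(N,A)$ is $2^{k(N,A)}w^{|A|}Z_r(H-N)$, where $Z_r$ is the partition function with $r$ colors. Its density with respect to $\nu$ is proportional to
\[
\frac{Z_r(H-N)}{r^{|V\setminus N|}(1+w/r)^{e(V\setminus N)}}.
\]
By \eqref{eq:delete} with $r$ in place of $q$, this density is decreasing in $N$. The FKG inequality therefore gives
\begin{equation}\label{eq:fkg1}
\tfrac2q\,\phi_H(u\conn v)\leq\nu(\mathcal E).
\end{equation}

Second, sample $h$ and let $N=\{x:h_x\neq0\}$. Put each edge $\{x,x'\}\in E(N)$ in $A$ independently with probability $1-1/Q(h_x,h_{x'})$. Note that $\pi(0)=r$ and $Q(0,0)=1+w/r$. Also $Q(i,j)=1$ whenever $ij\leq0$ and $(i,j)\neq(0,0)$. In particular, $h$ has constant sign on each component of $(N,A)$. Summing over these signs and over the absolute values shows that the law of $(N,A)$ is proportional to $\nu(N,A)J(A)$. By Lemma~\ref{lem:J} and the FKG inequality, $\Pr(\mathcal E)\geq\nu(\mathcal E)$.

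Given $N$, $A$ and $|h|$, the signs of the components are independent and uniform. Hence
\[
\E[h_uh_v]=\E\big[|h_uh_v|\,\one_{\mathcal E}\big]\geq\Pr(\mathcal E)\geq\nu(\mathcal E).
\]
Together with \eqref{eq:fkg1}, this proves the lemma.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:gauss}}

We pass to the Fourier dual, a standard way to bound the fluctuations of integer-valued heights \cite{FP,vEL}.

\begin{proof}[Proof of Lemma~\ref{lem:gauss}]
For $0<z<1$, let
\[
p_z(t):=\sum_{j\in\mathbb Z}z^{|j|}e^{\mathrm ijt}=\frac{1-z^2}{1-2z\cos t+z^2}>0.
\]
Then $P(j)=\frac1{2\pi}\int_{-\pi}^{\pi}\widehat P(t)e^{\mathrm ijt}\,dt$, where $\widehat P=p_{y^{-1/2}}+w/r$ is positive and even. Orient the edges. For $t\in[-\pi,\pi]^E$, let $\omega_u$ be the sum of $t_e$ over the edges leaving $u$, minus the sum over the edges entering $u$. Insert the integral for each edge in \eqref{eq:height} and sum over $h$. For real $s$ this gives
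\[
\E\,e^{\mathrm is\sum_ua_uh_u}=\widehat\E\exp\Big(\sum_u\big(\varphi_u(\omega_u+sa_u)-\varphi_u(\omega_u)\big)\Big),\qquad\varphi_u:=\ln p_{\lambda_u}.
\]
Here $\widehat\E$ refers to the probability density proportional to $\prod_e\widehat P(t_e)\prod_up_{\lambda_u}(\omega_u)$.

From $\varphi_u(t)=\ln(1-\lambda_u^2)+2\sum_{j\geq1}\lambda_u^j\cos(jt)/j$ we obtain $|\varphi_u''|\leq M:=2\lambda/(1-\lambda)^2$. The density is invariant under $t\mapsto-t$, so $\widehat\E\,\varphi_u'(\omega_u)=0$. Jensen's inequality and Taylor's theorem now give
\[
\E\cos\Big(s\sum_ua_uh_u\Big)\geq\exp\Big(-\frac{Ms^2}2\sum_ua_u^2\Big).
\]
Comparing the terms of order $s^2$ as $s\to0$ proves the lemma.
\end{proof}

\section{Remaining Proofs}\label{sec:LP}

It remains to prove Lemma~\ref{lem:LP}. We encode a coupling by a linear program, a method introduced by Moitra \cite{Moitra} and applied to spin systems with coupling independence by Chen et al.\ \cite{CFGZZ}. The coupling is the usual monotone exploration of a cluster (see, e.g., \cite{DCM}). In \cite{Moitra,CFGZZ}, additional constraints force every feasible solution to terminate quickly. Here none are needed, because termination depends on only one of the two configurations.

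\begin{proof}[Proof of Lemma~\ref{lem:LP}]
Let $H$ be a subgraph of $G$, let $e$ be an edge of $H$ with an endpoint $x$, and let $E'=E(H)\setminus\{e\}$. For $A\subseteq E'$ put
\[
z^+(A):=w^{|A|}q^{k(A\cup\{e\})},\qquad z^-(A):=w^{|A|}q^{k(A)}.
\]
Let $Z^\pm$ be the sums of these weights. After normalization, $z^+$ and $z^-$ are $\phi_H$ conditioned on $e$ being open and closed, respectively. We have $Z(H)/Z(H-e)=1+w\rho$, where $\rho:=Z^+/Z^-$, and our task is to estimate $\rho$. Fix an integer $R\geq2$. By \eqref{eq:tail},
\begin{equation}\label{eq:delta}
\delta:=\phi_H\big(|C_x|>R\mid e\text{ open}\big)\leq(1+q/w)Ke^{-cR}.
\end{equation}

\emph{The tree.} A node $\tau$ is a triple $(F,A^+,A^-)$ with $A^-\subseteq A^+\subseteq F\subseteq E'$. The root, denoted $o$, has $F=\emptyset$. Let $S$ be the vertex set of the component of $x$ under the edges $A^+\cup\{e\}$. If $|S|>R$, then $\tau$ is a \emph{bad leaf}. If $|S|\leq R$ and $F$ contains every edge of $E'$ meeting $S$, then $\tau$ is a \emph{good leaf}. Otherwise, let $f$ be the first edge of $E'\setminus F$ meeting $S$. The node then has three children $\tau00,\tau10,\tau11$. All three add $f$ to $F$, and they add $f$ to neither of $A^+,A^-$, to $A^+$ only, and to both, respectively.

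Every edge of $F$ meets $S$, so the tree has depth at most $\Delta R$ and at most $3^{\Delta R+1}$ nodes. Let $Z^\pm(\tau)$ be the sum of $z^\pm(A)$ over the sets $A$ with $A\cap F=A^\pm$. At a good leaf, $F$ consists exactly of the edges of $E'$ meeting $S$, and $A^-\subseteq A^+\subseteq E(S)$. Thus $Z^+(\tau)$ and $Z^-(\tau)$ share the factor $Z(H-S)$, and their ratio is explicit:
\[
\rho_\tau:=\frac{Z^+(\tau)}{Z^-(\tau)}=w^{|A^+|-|A^-|}\,q^{1-k(S,A^-)},
\]
where $k(S,A^-)$ counts the components of $(S,A^-)$.

\emph{The program.} There are variables $\alpha_\tau,\beta_\tau\geq0$ for every node. Minimize $\beta_o$ subject to $\alpha_o=1$ and
\begin{align*}
\alpha_{\tau00}=\alpha_{\tau10}+\alpha_{\tau11}=\alpha_\tau,\qquad
\beta_{\tau00}+\beta_{\tau10}=\beta_{\tau11}&=\beta_\tau&&\text{at internal nodes},\\
\rho_\tau\alpha_\tau&\leq\beta_\tau&&\text{at good leaves}.
\end{align*}
We claim that the optimum lies in $[(1-\delta)\rho,\rho]$.

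For the upper bound, consider an internal node $\tau$ with next edge $f$. Let $p^\pm$ be the probability under $z^\pm$ that $f$ is open, given $A\cap F=A^\pm$. By monotonicity, $p^+\geq p^-$. Descend from the root, moving to $\tau00,\tau10,\tau11$ with probabilities $1-p^+$, $p^+-p^-$ and $p^-$. Let $\Pr(\tau)$ be the probability of visiting $\tau$, and set
\[
\alpha_\tau=\Pr(\tau)\frac{Z^+}{Z^+(\tau)},\qquad\beta_\tau=\Pr(\tau)\frac{Z^+}{Z^-(\tau)}.
\]
The constraints at internal nodes follow from
\begin{align*}
Z^+(\tau00)&=(1-p^+)Z^+(\tau),&Z^+(\tau10)=Z^+(\tau11)&=p^+Z^+(\tau),\\
Z^-(\tau11)&=p^-Z^-(\tau),&Z^-(\tau00)=Z^-(\tau10)&=(1-p^-)Z^-(\tau).
\end{align*}
The constraints at good leaves hold with equality. Also $\alpha_o=1$ and $\beta_o=\rho$.

For the lower bound, take any feasible solution and fix $A\subseteq E'$. By the constraints at internal nodes, the values $\alpha_\tau$ of the leaves with $A\cap F=A^+$ sum to $1$. Likewise, the values $\beta_\tau$ of the leaves with $A\cap F=A^-$ sum to $\beta_o$. If the cluster of $x$ under $A\cup\{e\}$ has at most $R$ vertices, then all leaves of the first kind are good. Summing over $A$ gives
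\[
(1-\delta)Z^+\leq\sum_{\tau\text{ good}}\alpha_\tau Z^+(\tau)\leq\sum_{\tau\text{ good}}\beta_\tau Z^-(\tau)\leq\beta_oZ^-,
\]
which proves the claim.

\emph{Counting.} By \eqref{eq:delta}, we can take $R=O(\log(Kn/\eps))$ so that $\delta\leq\eps/(\Delta n)$. The program then has size $(Kn/\eps)^{O(1)}$ and rational coefficients of $O(R)$ bits, so it can be solved within the stated time. Delete the edges of $G$ one at a time, and multiply $q^n$ by the estimates of $1+w\rho$. The result lies between $(1-\eps)Z(G)$ and $Z(G)$.

\emph{Sampling.} Pick a vertex $v$ and list the $e^{O(R)}$ connected sets $S\ni v$ with $|S|\leq R$. Compute each $W(S)$ by enumeration. Using the equality in \eqref{eq:cluster} and the counting algorithm, estimate each $\phi_G(C_v=S)$ with relative error at most $\eps/(10n)$. Draw $S$ with probability proportional to its estimate, give it a uniform color, and recurse on $G-S$. Conditioned on $C_v=S$, the remaining edges have the law $\phi_{G-S}$. The omitted sets have total probability at most $Ke^{-cR}$. So, for a suitable $R=O(\log(Kn/\eps))$, each of the at most $n$ steps contributes at most $\eps/n$ to the total variation distance.
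\end{proof}

\end{document}
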